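\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{out*}{Outline}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Full}{\operatorname{Full}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Amenability and profinite isomorphisms of finitely presented groups}
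\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Grothendieck pair $N<G$ of finitely presented residually finite groups in which $N$ is elementary amenable, while $G$ has non-abelian free subgroups and infinitely many independent homogeneous quasimorphisms. Thus amenability is not a profinite invariant of finitely presented groups, which solves a problem of Kionke and Schesler. The same follows for stable commutator length and quasimorphisms, for which Fournier-Facio gave finitely generated examples. The groups are central extensions of alternating full groups of reversible stack machines.
\end{abstract}

\section{Introduction}

A \emph{Grothendieck pair} is a proper inclusion of finitely generated residually finite groups that induces an isomorphism of profinite completions. Grothendieck asked whether such a pair can consist of finitely presented groups \cite{Gro}. Platonov and Tavgen found finitely generated examples in 1986 \cite{PT}, and Bridson and Grunewald answered the original question in 2004 \cite{BG}. Many properties are now known to be invisible in the profinite completion, see the surveys \cite{Bri,KK}. However, the examples in which the two groups differ most radically come from constructions that do not provide finite presentations. We show that finite presentability does not restore rigidity.

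\begin{mainthm}
There exist finitely presented, residually finite, perfect groups $N<G$ such that the inclusion induces an isomorphism $\widehat N\to\widehat G$, and the following hold.
\begin{itemize}
\item $N$ is elementary amenable.
\item $G$ contains a non-abelian free subgroup, its space of homogeneous quasimorphisms is infinite-dimensional, and a finite-index subgroup of $G$ has a general type action on a tree.
\end{itemize}
\end{mainthm}

Intersecting $N$ with that finite-index subgroup gives a finitely presented Grothendieck pair in which the subgroup is amenable and the overgroup itself acts on the tree.

\subsection*{Amenability}

Kionke and Schesler \cite{KS} used branch groups to build a finitely generated Grothendieck pair with amenable subgroup and non-amenable overgroup. In their introduction they raise the problem of finding finitely presented examples. The Main Theorem solves it. To our knowledge, no finitely presented amenable group was known to share its profinite completion with a finitely presented non-amenable one, both being residually finite, even without an inclusion between them.

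It follows that amenability, elementary amenability and the existence of free subgroups are not profinite invariants of finitely presented groups. One cannot replace ``elementary amenable'' by ``virtually solvable'' or ``uniformly amenable'', as these two properties are profinite invariants (see \cite{KS} for the second).

\subsection*{Stable commutator length and quasimorphisms}

Fournier-Facio \cite{FF} proved that the vanishing of stable commutator length ($\scl$) and the existence of unbounded quasimorphisms are not profinite invariants, answering a question of Echtler and Kammeyer \cite{EK}. His overgroup is a limit of infinitely many Dehn fillings, and is not finitely presented.

Our theorem gives both results for finitely presented groups. Since $N$ is amenable and perfect, $\scl$ vanishes on $N$, all quasimorphisms on $N$ are bounded, and $H^k_b(N;\mathbb R)=0$ for all $k\geq1$. On the other hand, $\scl$ is unbounded on $G$ and $H^2_b(G;\mathbb R)$ is infinite-dimensional. We refer to \cite{Cal} for these standard implications.

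\subsection*{Method}

The usual sources of finitely presented groups with isomorphic completions do not apply. The fibre products of \cite{BG} surject onto non-elementary hyperbolic groups. Arithmetic examples \cite{Aka,EK} are linear, and a finitely generated amenable linear group is virtually solvable.

We use instead a reversible machine that moves tokens between eleven stacks and can test whether a stack is empty. It also carries a vector over $\F_2$, indexed by pairs of tokens, which it can modify but never reads. The number of tokens is conserved, and this gives residual finiteness. For $N$, the modifications are finitary. For $G$, we add one operation that acts along two entire stacks. If there are finitely many tokens, this operation is already available in $N$. If the stacks are infinite, its conjugates generate a free group, which finite quotients cannot see because Houghton's group permutes the generators.

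The main work is finite presentability. Setting aside the top token of a stack defines an endomorphism of the group of token operations, and these endomorphisms are locally conjugate to each other. A given relation involves few stacks, so we can use a stack that it does not involve, where the endomorphism is just a restriction to a direct factor. This lets us lift the endomorphisms to a finitely presented group, and there they produce the infinitely many relations that we need.

Several ingredients are borrowed. Controlling a profinite completion through finite normal subgroups goes back to Neumann's groups, see \cite{Pyb,KN}. Alternating full groups and their finite generation are due to Nekrashevych \cite{Nek}. The token moves come from Houghton's groups, and we present them by adapting Brown's argument \cite{Bro}. Related amenable groups appear in \cite{BS,BKS}. The model for using spare indices to propagate relations is the theorem of Krsti\'c and McCool on Steinberg groups \cite{KM}. Finally, the finitely presented simple amenable group of \cite{OAI} is also an alternating full group. Its finite presentation is obtained by the same two steps that we take: finding a finitely presented central extension, by conjugating local permutations, and then controlling a Schur multiplier. The relations there are propagated by the geometry of polygons, and we use no result from that paper.

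\begin{out*}
Section \ref{s:prelim} collects facts on central extensions and wreath products. Section \ref{s:construction} defines the groups, and Section \ref{s:fp} shows that their universal central extensions are finitely presented. In Section \ref{s:profinite} we compute the profinite completions and prove the Main Theorem. Section \ref{s:remarks} discusses the limits of the construction.
\end{out*}

\section{Preliminaries}
\label{s:prelim}

We write $[r]=\{1,\dots,r\}$ and $\N=\{0,1,\dots\}$. Homology has integer coefficients. If $A$ is a group and $U$ is a space, $C(U,A)$ is the group of locally constant maps $U\to A$.

\subsection{Central extensions}

A group is \emph{superperfect} if $H_1=H_2=0$. A perfect group $P$ has a universal central extension $\wt P$, which is superperfect and has kernel $H_2(P)$ \cite[\S5]{Mil}. It is functorial, commutes with finite direct products, and is finitely generated or finitely presented if $P$ is. It surjects onto every perfect central extension of $P$. We also use three standard facts.
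\begin{itemize}
\item[(C1)] Two homomorphisms from a perfect group that agree modulo the centre of the target are equal.
\item[(C2)] An element that centralises a perfect subgroup modulo the centre centralises it.
\item[(C3)] In a perfect group the upper central series stops at the centre (Gr\"un's lemma).
\end{itemize}

\begin{lemma}
\label{approx}
A surjection from a finitely presented group $P_0$ onto a superperfect group factors through a finitely presented superperfect quotient of $P_0$.
\end{lemma}

\begin{proof}
The target is a direct limit of finitely presented quotients of $P_0$, whose $H_1$ and $H_2$ are finitely generated. Homology commutes with direct limits, so there are two such quotients $P_1\to P_2$ with $P_1$ perfect and $H_2(P_1)\to H_2(P_2)$ zero. Then $P_1\to P_2$ lifts to $\wt P_2$, and the lift is onto because $\wt P_2$ is perfect.
\end{proof}

For a finite set $\Lambda$, let $P^{[\Lambda]}$ be the group of maps $\{0,1\}^\Lambda\to P$. It contains $P^{[\Lambda']}$ for $\Lambda'\subset\Lambda$. For $x\in P$ and $l\in\Lambda$, let $x_{[l]}$ equal $x$ on $\{\varepsilon_l=1\}$ and $1$ elsewhere. If $P$ is perfect, taking commutators shows that the constants and the $x_{[l]}$ generate $P^{[\Lambda]}$.

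\begin{lemma}
\label{three}
If $P$ is superperfect, then $P^{[\Lambda]}$ is the colimit of its subgroups $P^{[\Lambda']}$ with $|\Lambda'|\leq3$.
\end{lemma}

\begin{proof}
The colimit $C$ is perfect and surjects onto $P^{[\Lambda]}$. Let $C_{l,c}\leq C$ be generated by the functions supported on $\{\varepsilon_l=c\}$ that depend on at most one other coordinate. The subgroups $C_{l,0}$ and $C_{l,1}$ commute and generate $C$, so they are normal. Expanding $C=[C,\dots,C]$ shows that $C$ is generated by the normal subgroups $C_\varepsilon=\bigcap_lC_{l,\varepsilon_l}$, for $\varepsilon\in\{0,1\}^\Lambda$.

The element $x_{[l]}$ acts on $C_\varepsilon$ trivially if $\varepsilon_l=0$, and as the constant $x$ if $\varepsilon_l=1$. Hence every $g\in C$ acts on $C_\varepsilon$ as the constant $g(\varepsilon)$. So $C$ is a perfect central extension of the superperfect group $P^{[\Lambda]}$, and is equal to it.
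\end{proof}

\subsection{Wreath products}

Let $\cC$ be the class of groups whose $H_1$ and $H_2$ are finitely generated. It contains the finitely presented groups and the finitary symmetric groups $\Sym_\fin(X)$. By Mayer--Vietoris it is closed under amalgams over subgroups in $\cC$. By the Lyndon--Hochschild--Serre spectral sequence, it is closed under extensions in which the quotient is finitely generated or the kernel is perfect.

\begin{lemma}
\label{wreath}
Let $|X|\geq5$ and $W=\big(\bigoplus_XL\big)\rtimes\Sym_\fin(X)$. The commutator subgroup $W'$ is perfect and is generated by the conjugates of $3$-cycles, and $W/W'=H_1(L)\times\Z/2$. If $X$ is infinite, then $W'$ has no non-trivial finite quotient, and $L\in\cC$ implies $W'\in\cC$.
\end{lemma}

\begin{proof}
The quotient of $W$ by the normal closure of $\Alt_\fin(X)$ is $H_1(L)\times\Z/2$. So $W'$ is generated by conjugates of this simple group, which proves everything but the last claim.

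Let $X$ be infinite and $L\in\cC$. In the spectral sequence for $W$, the terms of total degree two are $H_2(\Sym_\fin(X))$, the group $H_1(L)\otimes\Z/2$ (by Shapiro's lemma), and a quotient of $H_2(L)\oplus(H_1(L)\otimes H_1(L))$. So $W\in\cC$. On any finitely generated subgroup, conjugation by an element of $W$ agrees with conjugation by an element of $W'$, so $W$ acts trivially on $H_2(W')$. We conclude with the resulting exact sequence $H_3(W/W')\to H_2(W')\to H_2(W)$.
\end{proof}

\section{The construction}
\label{s:construction}

\subsection{Stacks and operations}

Let $n=11$ and let $Y=(\N\cup\{\infty\})^n$, a compact space in which $\N^n$ is dense. A point $y$ describes $n$ \emph{stacks}, the $j$-th holding $y_j$ \emph{tokens}, numbered from the top. Let $T_y$ be the set of tokens. For a set $T$ put $T^+=T\sqcup\{*\}$, and let
\[V_y=\F_2[T_y^+]\otimes\F_2[T_y],\]
the vector space with basis $T_y^+\times T_y$.

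An \emph{arrow} $y\to y'$ is a pair consisting of a bijection $T_y\to T_{y'}$ and a linear isomorphism $V_y\to V_{y'}$. We view a bijection as an arrow by pairing it with the linear map it induces, and an automorphism of $V_y$ as an arrow by pairing it with the identity of $T_y$. We use three kinds of arrows.
\begin{itemize}
\item A \emph{rearrangement} lifts finitely many tokens off the tops of the stacks and puts them back on top, in any order and on any stacks. The rearrangements $y\to y$ form a group $H_y$.
\item A \emph{gate} is an automorphism of $V_y$ whose matrix differs from the identity only in entries indexed by $Z^+\times Z$, for a finite set $Z\subset T_y$. We say that it \emph{involves} the tokens in $Z$. Let $L_y$ be the group of gates if $|T_y|\geq4$, and $L_y=1$ otherwise.
\item The \emph{tape} is stack $1$ read upwards, followed by stack $2$ read downwards. Let $\theta$ be the endomorphism of $\F_2[T_y]$ that sends each tape token to the next one, if there is one, and all other tokens to $0$. For $z\in T_y$ put $v_z=*+z\in\F_2[T_y^+]$ and
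\[u(z)=1+v_zv_z^{\top}\otimes\theta.\]
\end{itemize}

We have $v_z^\top v_z=0$, so $u(z)^2=1$. For $z\neq z'$ we have $v_z^\top v_{z'}=1$. So if consecutive letters of $w=u(z_1)\cdots u(z_k)$ are distinct and $k\geq1$, then $w$ is a polynomial in $\theta$ with leading term $v_{z_1}v_{z_k}^\top\otimes\theta^k$. Therefore
\begin{equation}
\label{rank}
\operatorname{rank}(w-1)\geq y_1+y_2-k.
\end{equation}
Let $\Sigma_y$ be the subgroup of words of even length in the free product of copies of $\Z/2$ indexed by $T_y$. If the tape is infinite, \eqref{rank} shows that $z\mapsto u(z)$ embeds $\Sigma_y$ in $\operatorname{GL}(V_y)$, and that the image meets $L_y$ trivially.

An \emph{operation} is a family $b=(b_y)_{y\in U}$ of arrows $b_y\colon y\to b(y)$ such that $y\mapsto b(y)$ is a homeomorphism between clopen subsets of $Y$. Operations are composed on the largest possible domain, and $1_U$ is the identity on $U$. For a set $S$ of operations, let $[S]$ be the smallest set containing $S$ and $1_Y$ that is closed under composition, inversion, the complement $1_U\mapsto1_{Y\setminus U}$, and unions of two operations with disjoint domains and disjoint ranges. The arrows occurring in $[S]$ form a groupoid. Our generators are the following.
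\begin{itemize}
\item The \emph{move} $\mu_{jk}$, for $j\neq k$, is defined on $\{y_j\geq1\}$ and moves the top token of stack $j$ to the top of stack $k$.
\item If $y_3\geq4$, let $z_1,\dots,z_4$ be the top four tokens of stack $3$. For distinct $\alpha,\alpha'\in\{*,z_1,\dots,z_4\}\times\{z_1,\dots,z_4\}$, let $e_{\alpha\alpha'}$ be the corresponding elementary matrix.
\item With the same notation, $\beta=u(z_1)u(z_2)$.
\end{itemize}
We extend $e_{\alpha\alpha'}$ and $\beta$ by the identity on $\{y_3<4\}$, and set
\[\cR=[\mu_{jk}]\ \subset\ \cN=[\mu_{jk},e_{\alpha\alpha'}]\ \subset\ \cG=[\mu_{jk},e_{\alpha\alpha'},\beta].\]
The arrows of $\cR$ are the rearrangements. The domain of $\mu_{jk}^d$ is $\{y_j\geq d\}$, so $\cR$ contains $1_U$ for every clopen set $U$.

For $b\in\cR$, let $\sigma_k(b)$ be the operation that sets aside the top token of stack $k$, applies $b$ to the remaining tokens, and puts the token back on top of stack $k$. If $k\notin\{j,l\}$, then $\sigma_k(\mu_{jl})$ is the restriction of $\mu_{jl}$ to $\{y_k\geq1\}$. Otherwise it is $\mu_{mk}\mu_{jl}\mu_{km}$, for any $m\notin\{j,l\}$. So $\sigma_k$ preserves $\cR$.

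\begin{lemma}
\label{structure}
\begin{enumerate}
\item For $b\in\cG$, the set $\{y:b_y=1\}$ is clopen.
\item The orbits of $\cN$ and of $\cG$ on $Y$ are the finite sets $\{\sum y_j=m\}$ for $m\in\N$, and the sets $\{y:y_j=\infty\Leftrightarrow j\in J\}$ for $\emptyset\neq J\subset[n]$.
\item The isotropy groups are as follows. We have $\cN_y=L_y\rtimes H_y$. If the tape at $y$ is finite, then $\cG_y=\cN_y$. Otherwise $\cG_y/L_y=\Sigma_y\rtimes H_y$, where $H_y$ permutes the letters.
\item All $\cN_y$ are elementary amenable, and all $\cN_y$ and $\cG_y$ lie in $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
A move $\mu$ changes $\theta$ by a matrix $\delta$ supported on the top two tokens of the stacks, and
\begin{equation}
\label{commute}
\mu^{-1}u(\mu z)\mu=(1+v_zv_z^\top\otimes\delta)\,u(z).
\end{equation}
The first factor is a gate. Moreover, $u(z)$ conjugates a gate involving $Z$ to a gate involving $Z$, $z$ and the neighbours of $Z$ on the tape. So for a word $b$ in the generators we can write $b_y=\pi gw$, with $\pi$ a rearrangement, $g$ a gate, and $w$ a reduced word of even length in the $u(z)$. There is $d$ such that these expressions mention only the top $d$ tokens of each stack, and depend only on the numbers $\min(y_j,d)$.

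Now $b_y=1$ if and only if $\pi=1$ and $gw=1$. If $w$ is non-empty, \eqref{rank} excludes this once $y_1+y_2$ is large. So, after increasing $d$, the condition $b_y=1$ depends only on the numbers $\min(y_j,d)$. Every operation in $\cG$ is locally a word, which proves (1). Item (2) is clear, and (3) follows from the normal form and \eqref{rank}.

If $y\in\N^n$ the isotropy groups are finite. Otherwise $H_y$ is a Houghton group, that is, an extension with kernel $\Sym_\fin(T_y)$ and free abelian quotient of finite rank. The stabiliser of a token in $H_y$ has the same form. The group $L_y$ is locally finite, simple and superperfect, as a union of groups $\operatorname{SL}_d(\F_2)$ with $d\geq5$. Finally, the action on the Cayley tree of the free product shows that $\Sigma_y\rtimes H_y$ is an amalgam of two copies of $H_y$ over the stabiliser of a token. This gives (4).
\end{proof}

\subsection{Presenting the groupoids}

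Let $S$ be finite. The \emph{Cayley graph} of $[S]$ at $y$ has as vertices the arrows of $[S]$ starting at $y$, and its edges are given by composition with elements of $S$. Following \cite{NekH}, we call $[S]$ \emph{compactly presented} if there is one constant $c$ such that all these graphs become simply connected when loops of length at most $c$ are filled. This property of a family of graphs is invariant under quasi-isometries with uniform constants.

\begin{proposition}
\label{groupoid}
The groupoids $\cR$, $\cN$ and $\cG$ are compactly presented.
\end{proposition}

\begin{proof}
Throughout, ``bounded'' means bounded independently of $y$.

\emph{Rearrangements.} A loop touches finitely many tokens, so we may assume that $T=T_y$ is finite. The vertices of the Cayley graph are then the ways of arranging $T$ in $n$ stacks. Consider the cube complex whose vertices are the arrangements of subsets of $T$, the other tokens being \emph{in hand}. It has one cube for each vertex and each set of its non-empty stacks, spanned by lifting the top tokens of those stacks.

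If we use the number of placed tokens as a Morse function, every vertex but the empty arrangement has a non-empty simplex as descending link. So the complex is contractible. If we use instead the number $h$ of tokens in hand, the descending link is the $h\times n$ chessboard complex. This is $(\nu-2)$-connected for $\nu=\min\{h,n,\lfloor(h+n+1)/3\rfloor\}$ \cite{BLVZ}, hence simply connected for $h\geq3$. So the subcomplex $\{h\leq2\}$ is simply connected. Its $2$-cells are squares, and its $1$-skeleton is uniformly quasi-isometric to the Cayley graph.

\emph{Gates.} We work with paths modulo loops of length at most $c$, for $c$ large, and show that a path representing a trivial arrow is trivial. We know this for paths of moves. If $|T_y|<4$ there is nothing else to prove.

Let $s$ be one of the generators $e_{\alpha\alpha'}$, and let $\mathbf z$ be a $4$-tuple of distinct tokens of $T_y$. Put $s(\mathbf z)=\pi^{-1}s\pi$, where the rearrangement $\pi$ brings $\mathbf z$ to the top of stack $3$. Two choices of $\pi$ differ by a product of operations $\sigma_3^4(\mu_{jk})$, each of which commutes with $s$ by a bounded relation. So $s(\mathbf z)$ is well defined, and rearrangements permute these elements in the natural way.

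Any true relation among boundedly many $s(\mathbf z)$ now holds, since it becomes a loop of bounded length when all of its tokens are brought to the top of stack $3$. So each elementary matrix on $V_y$ has a well-defined lift, and the lifts satisfy the Steinberg relations. These relations present $\operatorname{SL}_d(\F_2)$ for $d\geq5$ \cite[\S9]{Mil}, so $L_y$ lifts isomorphically. Every path in $\cN$ is the product of a rearrangement and an element of $L_y$, which settles $\cN$.

\emph{The generator $\beta$.} Where $y_3<4$, $\beta$ is a loop of length one, so let $y_3\geq4$. If a rearrangement $\pi$ leaves the top four tokens of stack $3$ in place, then
\begin{equation}
\label{beta}
\pi^{-1}\beta^{\pm1}\pi\in L_y\,\beta^{\pm1}.
\end{equation}
Indeed, for $\pi=\sigma_3^4(\mu_{jk})$ this is a bounded relation, by \eqref{commute}, and the general case follows by induction. Given an elementary matrix $e\in L_y$, choose such a $\pi$ that brings its tokens to bounded depth. Then $\beta^{\pm1}$ conjugates $\pi e\pi^{-1}$ to a gate, by a bounded relation. By \eqref{beta}, it also conjugates $e$ to a gate. So the groups $L_y$ are normal, and we may work modulo them.

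By \eqref{beta}, we can now define $\beta(\mathbf z)$ as we defined $s(\mathbf z)$. Bringing tokens to the top of stack $3$ shows that it depends only on the first two entries of $\mathbf z$, and that $\beta(z,z')\beta(z',z'')=\beta(z,z'')$, where $\beta(z,z)=1$. These relations present $\Sigma_y$. So a path representing a trivial arrow equals, modulo $L_y$, the image of some $w\in\Sigma_y$. If the tape is infinite, then $w=1$ by \eqref{rank}. If it is finite, we can define $\beta(\mathbf z)$ using a rearrangement that empties the tape. There $\beta$ is a loop of length one, so $\beta(\mathbf z)=1$. In both cases the path lies in $L_y$, and hence is trivial.
\end{proof}

\subsection{Alternating groups}

Let $\cS=[S]\subset\cG$ and let $I$ be a finite set. An element of the \emph{full group} $\Full(\cS,I)$ is a permutation of $Y\times I$ with an arrow $y\to y'$ attached to each assignment $(y,i)\mapsto(y',i')$. We require that, for each $i$ and $i'$, these arrows form an operation in $\cS$. An element is \emph{trivial at} a point if it fixes the point and the attached arrow is the identity. The other points form its \emph{support}, which is clopen by Lemma \ref{structure}.

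A \emph{frame} is a tuple $b=(b_i)_{i\in I}$ of operations in $\cS$ with a common domain $U$. For $a\in\Alt(I)$, let $a_b$ send $(b_i(y),i)$ to $(b_{a(i)}(y),a(i))$ along $b_{a(i)}b_i^{-1}$, for $y\in U$, and be trivial elsewhere. The \emph{alternating group} $\Alt(\cS,I)$ is generated by all the $a_b$. It is perfect if $|I|\geq5$. When all $b_i=1_U$ we write $a_U$, and we call $a=a_Y$ a \emph{constant}. For a $3$-cycle only three entries of the frame matter. The next lemma is a version of Nekrashevych's finite generation theorem \cite{Nek}.

\begin{lemma}
\label{generation}
If $|I|\geq6$, then $\Alt([S],I)$ is generated by the constants and, for each $s\in S$, one $3$-cycle with frame $(s,1_U,1_U)$, where $U$ is the domain of $s$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the subgroup they generate. Call $b\in[S]$, with domain $U$, \emph{good} if $\Delta$ contains one, hence every, $3$-cycle with frame $(b,1_U,1_U)$. We show that the good operations are closed under the rules defining $[S]$. This is clear for complements and unions.

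Let $b$ be good, and let $\bar b$ be a frame with three entries $b$ and all other entries $1_U$. The $3$-cycles with frame $(b,1_U,1_U)$ generate $\Alt(I)_{\bar b}$, so this group lies in $\Delta$. It follows that $1_U$ and $b^{-1}$ are good. Suppose that $1_{U'}$ is also good, and let $a'$ be a $3$-cycle on entries $1_U$ of $\bar b$. The commutator $[a_{\bar b},a'_{U'}]$ is $[a,a']$ in the frame $\bar b$ restricted to $U\cap U'$. These commutators generate a copy of $\Alt(I)$, so $b|_{U\cap U'}$ is good.

Let $b$ and $c$ be good. To show that $bc$ is good we may assume, by the above, that the range of $c$ lies in $U$. The product of a $3$-cycle with frame $(b,1_U,1_U)$ and a suitable constant is supported on three indices, and acts by $b$ on $U\times\{i\}$ for one of them, $i$. It conjugates a $3$-cycle with frame $(c,1,1)$, on $i$ and two new indices, to one with frame $(bc,1,1)$. So all of $[S]$ is good. The same conjugation changes the entries of a frame $(1_U,1_U,1_U)$ one at a time into those of any frame with domain $U$.
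\end{proof}

\section{Finite presentation}
\label{s:fp}

From now on the index set is $[8]\times[16]$. We call the first coordinate the \emph{sheet} and the second the \emph{layer}. Let $A$ be the universal central extension of $\Alt(16)$, a finite group.

\begin{theorem}
\label{fp}
For $\cS=\cN$ and $\cS=\cG$, the universal central extension of $\Gamma=\Alt(\cS,[8]\times[16])$ is finitely presented.
\end{theorem}

\subsection{Lifting the endomorphisms}

Let $M=\Alt(\cR,[8]\times[16])$. Setting aside a token defines commuting endomorphisms $\sigma_k$ of $M$, where $\sigma_k(g)$ is trivial on $\{y_k=0\}$.

A \emph{window} is a pair $W=(J,I)$ of a set of stacks and a set of sheets, with $3\leq|J|\leq7$ and $1\leq|I|\leq4$. It is \emph{small} if $|J|=3$ and $|I|\leq2$. Put $W+k=(J\cup\{k\},I)$ and
\[M_W=\Alt\big([\mu_{jk}:j,k\in J],\,I\times[16]\big)\leq M.\]
By Lemma \ref{generation}, $M_W$ is finitely generated, and it is generated by the groups of the small windows inside $W$. For small $W$ we have $\sigma_k(M_W)\subset M_{W+k}$. We need two more observations.

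First, if $k\notin J$, an element $g\in M_W$ preserves $y_k$, and $\sigma_k(g)$ is its restriction to $\{y_k\geq1\}$. So for every set $\Lambda$ of stacks disjoint from $J$ there is a homomorphism
\begin{equation}
\label{product}
M_W^{[\Lambda]}\to M,\qquad g\mapsto g,\quad g_{[l]}\mapsto\sigma_l(g).
\end{equation}

Second, for stacks $k\neq l$ and sheets $i\neq i'$, some small window with sheets $\{i,i'\}$ has an element $c_{kl}^{ii'}$ that acts on $\{y_k\geq1\}\times\{i\}\times[16]$ by $\mu_{kl}$, keeping the sheet and the layer. Indeed, take $a\cdot a_b$, where $a$ is the even permutation exchanging the two sheets, and $b$ is $\mu_{kl}$ on sheet $i'$ and the identity of $\{y_k\geq1\}$ on sheet $i$. If $g$ is supported on the sheets $I$, and $i\mapsto i'$ injects $I$ into its complement, then
\begin{equation}
\label{conjugate}
c\,\sigma_k(g)\,c^{-1}=\sigma_l(g),\qquad\text{where } c=\prod_{i\in I}c_{kl}^{ii'}.
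\end{equation}

For each small window $W$, choose a finite generating set $X_W$ of $\wt M_W$. If $W$ has one sheet, let $X_W$ contain a copy of $A$ lifting the constants. Let $X$ be the disjoint union of the $X_W$. For any window $W$, let $X(W)$ be the union of the $X_{W'}$ over small $W'\subset W$; it generates $\wt M_W$. For $x\in X_W$, choose a word $\sigma_k(x)$ in $X(W+k)$ representing the image of $x$ under $\wt\sigma_k\colon\wt M_W\to\wt M_{W+k}$. This defines endomorphisms $\sigma_k$ of the free group on $X$. For windows with one sheet, we make the same choices on all sheets. Also write each $c_{kl}^{ii'}$ as a word in the generators of its small window. Consider the following finite set of relations.
\begin{itemize}
\item[(R1)] Generators whose windows have disjoint sets of sheets commute.
\item[(R2)] Equation \eqref{conjugate}, for $g\in X_{(J,I)}$ and every injection of $I$ into its complement.
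\item[(R3)] $\sigma_k\sigma_l(x)=\sigma_l\sigma_k(x)$, for $x\in X$.
\item[(R4)] $x\sigma_j(x)^{-1}$ commutes with $\sigma_j(x')$, for $x\in X_{(J,I)}$, $j\notin J$ and $x'\in X$.
\item[(R5)] Each copy of $A$ satisfies the multiplication table of $A$, and copies on the same sheet are equal.
\end{itemize}
Each relation involves at most seven stacks and four sheets. By (C1) and (C2), it holds in $\wt M_W$ for some window $W$.

\begin{proposition}
\label{lift}
The map from the free group on $X$ to $M$ factors through a finitely presented quotient $B$ in which (R1)--(R5) hold, and to which all $\sigma_k$ descend.
\end{proposition}

\begin{proof}
By Lemma \ref{approx}, for each window $W$ there is a finitely presented superperfect group $P_W\to\wt M_W$, generated by $X(W)$, in which any prescribed finite set of relations of $\wt M_W$ holds. Choosing these groups for small windows first, we arrange the following.
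\begin{itemize}
\item Each of the relations (R1)--(R5) holds in some $P_W$.
\item For small $W'\subset W$, the inclusion of generators defines a homomorphism $P_{W'}\to P_W$.
\item For small $W'$ and a stack $l$ outside $W'$, the formulas $x\mapsto x$ and $x_{[l]}\mapsto\sigma_l(x)$ define a homomorphism $P_{W'}^{[\{l\}]}\to P_{W'+l}$.
\end{itemize}
Let $B$ be generated by $X$, subject to the following condition: for each window $W=(J,I)$ and each set $\Lambda$ of at most three stacks disjoint from $J$, the formulas $x\mapsto x$ and $x_{[l]}\mapsto\sigma_l(x)$ define a homomorphism $P_W^{[\Lambda]}\to B$. This amounts to finitely many relators. They imply (R1)--(R5), and they hold in $M$ by \eqref{product}.

Let $w$ be a relator coming from $(W,\Lambda)$. As $n=11$, there is a stack $k\notin J\cup\Lambda$. By Lemma \ref{three}, the same formulas define a homomorphism $\chi\colon P_W^{[\Lambda\cup\{k\}]}\to B$. Let $x\in X_{W'}$ with $W'\subset W$ small, let $l\in\Lambda$, and let $x_{[k][l]}$ equal $x$ on $\{\varepsilon_k=\varepsilon_l=1\}$ and $1$ elsewhere. The composite
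\[P_{W'}^{[\{k,l\}]}=\big(P_{W'}^{[\{l\}]}\big)^{[\{k\}]}\longrightarrow P_{W'+l}^{[\{k\}]}\longrightarrow B\]
agrees on generators with the map induced by $\chi$. Therefore $\chi(x_{[k][l]})=\sigma_k(\sigma_l(x))$. So the restriction of $\chi$ to the factor $\{\varepsilon_k=1\}$ is a homomorphism $P_W^{[\Lambda]}\to B$ with $x\mapsto\sigma_k(x)$ and $x_{[l]}\mapsto\sigma_k(\sigma_l(x))$. Hence $\sigma_k(w)=1$ in $B$.

Now let $k'$ be any other stack. The letters of $w$ have their sheets in $I$, and $|I|\leq4$, so $I$ injects into its complement. By (R1) and (R2), a single element $c\in B$ conjugates $\sigma_k(x)$ to $\sigma_{k'}(x)$ for all letters $x$ of $w$. So $\sigma_{k'}(w)=1$ as well.
\end{proof}

Let $B^i\leq B$ be generated by the sets $X_{(J,\{i\})}$, and let $B^i_j$ be generated by those with $j\notin J$. Both contain the copy of $A$ on sheet $i$. The group $B^i$ is invariant under all $\sigma_k$, and $B_j^i$ under those with $k\neq j$. By (R4), the formula $\rho_j(g)=g\sigma_j(g)^{-1}$ defines a homomorphism on $B^i_j$ whose image commutes with $\sigma_j(B)$. It lifts the restriction to $\{y_j=0\}$.

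We also let $\sigma_j$ act on $C(Y,A)$, by translating a function one step in coordinate $j$ and extending it by $1$. For $v\in\N^n$ put $\sigma^v=\prod_j\sigma_j^{v_j}$. The functions $\sigma^v(a)$, with $a\in A$ constant, generate $C(Y,A)$. Those with $v_j=0$ generate the functions independent of $y_j$.

\begin{lemma}
\label{functions}
For each sheet $i$, there is a homomorphism $\varphi_i\colon C(Y,A)\to B^i$ sending the function $\sigma^v(a)$ to the element $\sigma^v(a)$, for all $v$ and $a$.
\end{lemma}

\begin{proof}
On constants this is (R5). Suppose that $\varphi_i$ is defined on functions of $y_1,\dots,y_{j-1}$. Its image lies in $B_j^i$. A function $h$ of $y_1,\dots,y_j$ is a sequence $(h_t)_{t\in\N}$ of such functions, constant for $t\geq d$. Put
\[\varphi_i(h)=\Big(\prod_{t<d}\sigma_j^t\rho_j\varphi_i(h_t)\Big)\cdot\sigma_j^d\varphi_i(h_d).\]
The homomorphisms $\sigma_j^t\rho_j$ for $t<d$, together with $\sigma_j^d$, have pairwise commuting images. The result does not depend on $d$, because $g=\rho_j(g)\sigma_j(g)$. So this is a homomorphism, and it has the required values by (R3).
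\end{proof}

\subsection{A finitely presented cover}

Let $Y'=Y\times[8]$ and $K=C(Y',A)$. The group $K$ maps to $\Gamma$ by permuting layers. By (R1), the $\varphi_i$ combine to a lift $\varphi\colon K\to B$. For $P\subset[16]$, let $A_P\leq A$ be the preimage of $\Alt(P)$, and let $K_P=C(Y',A_P)$. For clopen $U\subset Y'$, let $a_U\in K$ equal $a$ on $U$ and $1$ elsewhere.

Let $\tau\in\cR$ exchange the top two tokens of stack $3$ when $y_3\geq4$, and be the identity otherwise. Then $\beta\tau$ is an involution. By a \emph{label} we mean one of the involutions $e_{\alpha\alpha'}$ or, if $\cS=\cG$, the involution $\beta\tau$. Labels and moves generate $\cS$. Every label commutes with
\[S_0=\{\mu_{12},\ \sigma_3^4(\mu_{34})\}\cup\{\mu_{4j}:j\geq5\}\cup\{1_{\{y_3\geq d\}}:d\leq4\},\]
since these operations preserve the ordered tape and the top four tokens of stack $3$. Considering the domains of their powers shows that $[S_0]$ contains $1_U$ for every clopen $U\subset Y$.

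Let $F_0$ be a free product of copies of $\Alt(8)$, one for the constants and one for each frame $(\mu_{jk},1,\dots,1)$. By Lemma \ref{generation}, it surjects onto $\Alt(\cR,[8])$. Let $F$ be the free product of $F_0$ with groups $\langle s^I\rangle$ of order two, for each label $s$ and each $I\subset[8]$ with $|I|\geq7$. We let $s^I$ act by $s$ on the sheets in $I$, so that suitable products act by $s$ on a single sheet. Then $F$ is finitely presented, has finite abelianisation, and maps to $\Full(\cS,[8])$. Every arrow of $\cS$, with any initial and final sheets, is realised by an element of $F$.

The group $F^{16}$ acts layer by layer. We write $f_p$ for $f\in F$ acting on layer $p$, and identify $F$ with the diagonal. Let $\Gamma^+$ be the subgroup of the full group generated by the images of $K$ and $F^{16}$. It contains $\Gamma$, by Lemma \ref{generation}, and it normalises $\Gamma$, because labels carry frames to frames.

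\begin{proposition}
\label{cover}
There is a finitely presented group $E\to\Gamma^+$, generated by homomorphic images of $K$ and $F^{16}$ that lift the given actions, in which the following hold.
\begin{itemize}
\item[(E1)] $fhf^{-1}=h\circ f^{-1}$, for $f\in F$ and $h\in K$.
\item[(E2)] $af_pa^{-1}=f_{a(p)}$, for constant $a\in A$.
\item[(E3)] $f_p$ commutes with $K_P$ if $p\notin P$.
\item[(E4)] If $f\in F$ is trivial at $y\in Y'$, then $f_p$ commutes with $C(U,A)$ for some clopen neighbourhood $U$ of $y$.
\end{itemize}
\end{proposition}

\begin{proof}
We start from $B*F^{16}$, with $K$ mapping in by $\varphi$, and add finitely many relations that hold in $\Gamma^+$. First we set each generator of $B$ equal to a word in $\varphi(K)$ and $F^{16}$.

We verify (E1) on the free factors of $F$. Write $x^i$ for the copy on sheet $i$ of a generator $x$ with one sheet. By our choices, $\varphi_i(h)$ is represented by the same word in the $x^i$ for all $i$. For a constant $f\in\Alt(8)$, it is thus enough to impose $fx^if^{-1}=x^{f(i)}$.

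Next let $f=a_b$ with $b=(\mu_{jk},1,\dots,1)$. Put $j_1=k$, and $j_i=j$ for $i\neq1$. On sheet $i$, the element $f$ is trivial where $y_{j_i}=0$. Elsewhere it moves the top token of stack $j_i$ to stack $j_{a(i)}$ and passes to sheet $a(i)$. So we may impose that $f$ commutes with the finitely generated group $\rho_{j_i}(B^i_{j_i})$, and that
\[f\,\sigma_{j_i}(x^i)\,f^{-1}=\sigma_{j_{a(i)}}(x^{a(i)})\quad\text{for all }x.\]
Every $h\in C(Y,A)$ has the form $h_0\sigma_{j_i}(h_0)^{-1}\cdot\sigma_{j_i}(h_1)$ with $h_0$ independent of $y_{j_i}$. Then $\varphi_i(h)=\rho_{j_i}\varphi_i(h_0)\cdot\sigma_{j_i}\varphi_i(h_1)$, and (E1) follows for $f$. So it holds for $F_0$.

For $s^I$, which fixes every point of $Y'$, choose a finitely generated subgroup $F_I\leq F_0$ that maps onto $\Alt([S_0],I)$. Its image contains the $3$-cycles of sheets over every clopen set $U\subset Y$, so each set $U\times\{i\}$ with $i\in I$ is the intersection of a sheet and a translate of another. As $A$ is perfect, $C(Y\times I,A)$ is generated by the $F_I$-conjugates of the finite group $A^I$. We impose that $s^I$ commutes with $F_I$, with $A^I$, and with $B^i$ for $i\notin I$. Then it commutes with $K$, which completes (E1).

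Condition (E2) is a finite set of relations. For (E3), let $P=[16]\setminus\{p\}$. As above, $K_P$ is generated by the $F$-conjugates of $A_P^{[8]}$. The diagonal $F$ normalises the $p$-th factor of $F^{16}$, so it suffices to make this factor commute with $A_P^{[8]}$.

For (E4), consider the graphs whose vertices are the arrows, with final sheet, realised by $F$ at a point of $Y'$, and whose edges are given by generators of $F$. They are uniformly quasi-isometric to the Cayley graphs of $\cS$. So Proposition \ref{groupoid} gives a finite set of elements $r\in F$ with the following property. If $U_r$ is the clopen set where $r$ is trivial, then every $f$ trivial at $y$ is a product of conjugates $g^{-1}rg$ with $g(y)\in U_r$. Impose that $r_p$ commutes with $a_{U_r}$, for all $r$, $p$ and $a\in A$. These $a_{U_r}$ and $C(U_r,A_{[16]\setminus\{p\}})$ generate $C(U_r,A)$, so by (E3) the element $r_p$ commutes with this group. By (E1), $(g^{-1}rg)_p$ commutes with $C(g^{-1}U_r,A)$. This gives (E4).
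\end{proof}

\subsection{Proof of Theorem \ref{fp}}

We show that the kernel of $E\to\Gamma^+$ centralises $K$. Fix $y\in Y'$. Let $\Omega$ be the set of $5$-tuples $\omega=(g_t,p_t)_{t\in[5]}$, where $g_t$ is an arrow of $\cS$ leading from $y$ to a point $y_t\in Y'$, where $p_t\in[16]$, and where the five points $(y_t,p_t)$ are distinct. The group $E$ acts on $\Omega$ through $\Gamma^+$. Call $\omega$ \emph{spread} if the layers $p_t$ are distinct. The spread tuples form the orbit of $\omega_0=(1_y,t)_t$ under $F^{16}\rtimes A$.

A \emph{germ} is a family of homomorphisms $A_{[5]}\to E$ indexed by the clopen neighbourhoods $U$ of $y$. Two families are identified if they agree for all sufficiently small $U$. The group $E$ acts on germs by conjugation. Let $\psi$ be the germ $a\mapsto a_U$. We construct an $E$-equivariant map $\omega\mapsto\psi_\omega$ with $\psi_{\omega_0}=\psi$.

\emph{Step 1: spread tuples.} The stabiliser of $\omega_0$ in $F^{16}\rtimes A$ is generated by $A_{[16]\setminus[5]}$, by the $f_p$ with $p>5$, and by the $f_p$ with $f$ trivial at $y$. These fix $\psi$, by (C2), (E3) and (E4) respectively. So $\psi_{g\omega_0}=g\psi$, for $g\in F^{16}\rtimes A$, defines $\psi_\omega$ on spread tuples.

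\emph{Step 2: if $h\in K$ and both $\omega$ and $h\omega$ are spread, then $h\psi_\omega=\psi_{h\omega}$.} Call $h$ \emph{elementary} for $\omega$ if $h\in K_P$ for a set $P$ containing at most one layer of $\omega$. In that case we can write $\omega=g\omega_0$ with $g=fa$, where $a\in A$, and $f\in F^{16}$ has the same entry in all layers of $P$. By (E1) and (E3), the element $h'=g^{-1}hg$ lies in $K$. Near $y$ it equals a constant $a'$, so $h'\psi=a'\psi$ and $h'\omega_0=a'\omega_0$. Thus $h\psi_\omega=ga'\psi=\psi_{h\omega}$.

In general, a constant $3$-cycle through two unoccupied layers is elementary, and moves one entry of a tuple to an unoccupied layer. A sequence of these takes $h\omega$ to $\omega$, so we may assume $h\omega=\omega$. Write $h$ as a product of elements $a_U$ over a clopen partition. Each $a$ lies in $A_{P_0}$, where $P_0$ is the complement of $\{p_t:y_t\in U\}$. Fix two layers $q,q'$ unoccupied by $\omega$. Then $A_{P_0}$ is generated by the groups $A_{\{p,q,q'\}}$ with $p\in P_0$. So $h$ is a product of elementary elements that fix $\omega$, and it fixes $\psi_\omega$.

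\emph{Step 3: all tuples.} For any $\omega$, entries in the same layer have distinct points $y_t$, so some $h\in K$ makes $h\omega$ spread. Put $\psi_\omega=h^{-1}\psi_{h\omega}$. By Step 2, this is well defined and $K$-equivariant.

Let $f\in F$ and $P\subset[16]$ with $|P|\in\{7,8\}$, and put $f_P=\prod_{p\in P}f_p$. Alternating groups of degree at least $7$ are $5$-transitive, so we can choose $h\in K_PK_{[16]\setminus P}$. By (E1) and (E3), the element $h'=f_Phf_P^{-1}$ lies in $K$. Therefore
\[f_P\psi_\omega=h'^{-1}f_P\psi_{h\omega}=h'^{-1}\psi_{f_Ph\omega}=\psi_{f_P\omega}.\]
These $f_P$ generate $F^{16}$, so the map is $E$-equivariant.

\emph{Conclusion.} An element $w$ of the kernel fixes $\omega_0$, hence $\psi$. So there is a clopen neighbourhood $U_y$ of $y$ such that $w$ commutes with $a_U$ whenever $a\in A_{[5]}$ and $y\in U\subset U_y$. These elements generate $C(U_y,A_{[5]})$. By compactness, $w$ centralises $K_{[5]}$. The kernel is normal, so it centralises the normal closure $E_0$ of $K_{[5]}$, which is perfect and contains $K$.

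By (E2), the commuting factors of $F^{16}$ coincide in $E/E_0$. So $E/E_0$ is a quotient of the finite group $H_1(F)$, and $E_0$ is finitely presented and contains the image of $F_0^{16}$. The image of $E_0$ in $\Gamma^+$ lies in the normal subgroup $\Gamma$, and equals it by Lemma \ref{generation}. Thus $E_0$ is a finitely presented perfect central extension of $\Gamma$, and $\wt\Gamma=\wt E_0$ is finitely presented. \qed

\section{Profinite completions}
\label{s:profinite}

\subsection{A filtration}

We keep $\cS$ and $\Gamma$ as in Theorem \ref{fp}, and write $I=[8]\times[16]$. For an orbit $O\subset Y$ and $y\in O$, the finitely supported permutations of $O\times I$ with attached arrows form the wreath product $W_O$ of $\cS_y$ with $\Sym_\fin(O\times I)$. Let $D_O$ be its commutator subgroup. We write $D_m$ when $O=\{\sum y_j=m\}$, and $D_\infty$ when $O$ is the single point $\infty=(\infty,\dots,\infty)$. All other orbits are infinite. By Lemma \ref{structure}, the groups $D_m$ are finite, and are the same for $\cN$ and $\cG$.

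Let $\Gamma_k$ be the normal subgroup of elements that are trivial at all points with more than $k$ infinite coordinates.

\begin{lemma}
\label{filtration}
The group $\Gamma$ embeds in $\prod_mD_m$, with $\Gamma_0=\bigoplus_mD_m$, and $\Gamma/\Gamma_{n-1}=D_\infty$. For $1\leq k<n$,
\[\prod_OD_O\ \leq\ \Gamma_k/\Gamma_{k-1}\ \leq\ \prod_OW_O,\]
where $O$ runs over the finitely many orbits with exactly $k$ infinite coordinates. The group $\Gamma$ acts trivially on each $W_O/D_O$. Moreover, $\Gamma/\Gamma_0\in\cC$.
\end{lemma}

\begin{proof}
Let $0\leq k\leq n$. The points with exactly $k$ infinite coordinates form a closed discrete subset of the set of points with at most $k$. The support of an element of $\Gamma_k$ is compact, so it contains finitely many of them. Thus restriction embeds $\Gamma_k/\Gamma_{k-1}$ in $\bigoplus_OW_O$, where $\Gamma_{-1}=1$.

By Lemma \ref{wreath}, $D_O$ is generated by conjugates of $3$-cycles, and it suffices to use those whose three points have distinct indices in $I$. Such an element is given by three arrows starting at a point $y\in O$. Extend them to a frame on a neighbourhood of $y$ where the finite coordinates of $y$ are constant. The resulting $3$-cycle lies in $\Gamma_k$ and restricts to the given element. So the image contains $\bigoplus_OD_O$.

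On a finite orbit, the perfect group $\Gamma$ acts through $D_O$. Since supports are open and $\N^n$ is dense, the first sentence follows. On any given element of $W_O$, conjugation by an element of $\Gamma$ agrees with an inner automorphism, so the action on $W_O/D_O$ is trivial.

The group $\cS_\infty$ is finitely presented, by Proposition \ref{groupoid}. The kernel of the sum map $\cS_\infty^I\to H_1(\cS_\infty)$ has finite index in $D_\infty$. It is finitely presented, as is every subgroup of a finite product of finitely presented groups that surjects onto each pair of factors \cite{BHMS}. So $D_\infty\in\cC$. We obtain $\Gamma/\Gamma_0$ from $D_\infty$ by successive extensions with finitely generated quotients. The kernels are finitely generated abelian, or finite products of groups $D_O$ with $O$ infinite, and lie in $\cC$ by Lemmas \ref{wreath} and \ref{structure}.
\end{proof}

Let $\overline H=H_\infty/\Alt_\fin(T_\infty)$, and let $D_*$ be the commutator subgroup of $\overline H\wr\Sym(I)$. This group is perfect and virtually polycyclic, and does not depend on $\cS$. The map $\cS_\infty\to\overline H$ induces a surjection $\Gamma\to D_*$.

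\begin{lemma}
\label{top}
The kernel of $D_\infty\to D_*$ has no non-trivial finite quotient.
\end{lemma}

\begin{proof}
Let $R$ be the kernel of $\cS_\infty\to\overline H$. A finite or abelian quotient of $R$ kills the infinite simple groups $L_\infty$ and $\Alt_\fin(T_\infty)$. For $\cN$, these generate $R$. For $\cG$, the remaining generators are the $u(z)u(z')$ with $z\neq z'$. They are conjugate under $\Alt_\fin(T_\infty)$ modulo $L_\infty$, so they have a common image $x$. The relation $u(z)u(z')\cdot u(z')u(z'')=u(z)u(z'')$ gives $x^2=x$. So $R$ is perfect and has no non-trivial finite quotient, and the kernel in question is $R^I$.
\end{proof}

\subsection{The Grothendieck pair}

Consider the residually finite group
\[\Pi=\Big(\prod_m\wt D_m\Big)\times\wt D_*,\]
and let $\Gamma^\flat$ be the image of the natural map $\wt\Gamma\to\Pi$.

\begin{proposition}
\label{completion}
The group $\Gamma^\flat$ is a finitely presented, residually finite, perfect central extension of $\Gamma$. Its inclusion in $\Pi$ identifies its profinite completion with the product of $\prod_m\wt D_m$ and the profinite completion of $\wt D_*$.
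\end{proposition}

\begin{proof}
By Lemma \ref{filtration}, each product $\prod_{m\leq d}D_m$ is a direct factor of $\Gamma$. So $\prod_{m\leq d}\wt D_m$ is a direct factor of $\wt\Gamma$. These factors generate a normal subgroup $\wt D$ of $\wt\Gamma$, which maps isomorphically onto $\bigoplus_m\wt D_m\leq\Pi$.

Let $Z$ be the kernel of $\wt\Gamma\to\Pi$. As $\Gamma$ embeds in $\prod_mD_m$, the group $Z$ lies in the kernel of $\wt\Gamma\to\Gamma$. It meets $\wt D$ trivially, so it embeds in the kernel of the perfect central extension $\wt\Gamma/\wt D\to\Gamma/\Gamma_0$. That kernel is a quotient of $H_2(\Gamma/\Gamma_0)$, which is finitely generated. So $Z$ is finitely generated, and $\Gamma^\flat=\wt\Gamma/Z$ is finitely presented by Theorem \ref{fp}.

We claim that every finite quotient $\Phi$ of $\wt\Gamma/\wt D$ factors through $\wt D_*$. By Lemmas \ref{wreath}, \ref{filtration} and \ref{top}, the kernel of $\wt\Gamma/\wt D\to D_*$ has a finite series of subgroups, normal in $\wt\Gamma/\wt D$, in which each factor is central or has no non-trivial finite quotient. So its image in $\Phi$ lies in a term of the upper central series, and by (C3) in the centre. Thus $\Phi$ is a central extension of a quotient of $D_*$, and receives a lift $\wt D_*\to\Phi$. By (C1), the composite $\wt\Gamma\to\wt D_*\to\Phi$ is the given map. This proves the claim.

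In any finite quotient of $\wt\Gamma$, the images of the $\wt D_m$ are perfect and commute pairwise. The non-trivial ones are therefore distinct, so they are trivial for all $m$ larger than some $d$. Applying the claim to the direct complement of $\prod_{m\leq d}\wt D_m$, we see that the quotient map factors through $\big(\prod_{m\leq d}\wt D_m\big)\times\wt D_*$. Conversely, $\Gamma^\flat$ surjects onto each of these groups.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $N$ and $G$ be the groups $\Gamma^\flat$ for $\cS=\cN$ and $\cS=\cG$. The inclusion $\Alt(\cN,I)\leq\Alt(\cG,I)$ commutes with the maps to $D_m$ and $D_*$, so $N\leq G\leq\Pi$. By Proposition \ref{completion}, both groups are finitely presented, residually finite and perfect, and the inclusion induces an isomorphism of profinite completions.

For $\cN$, all the groups $W_O$ are elementary amenable, by Lemma \ref{structure}. By Lemma \ref{filtration}, so is $\Alt(\cN,I)$, and hence so is its central extension $N$.

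Let $Q=\Sigma_\infty\rtimes H_\infty$. The group $G$ surjects onto the commutator subgroup of $Q\wr\Sym(I)$, and the stabiliser of an index in $I$ surjects onto $Q$. The group $Q$ acts on the Cayley tree of the free product of copies of $\Z/2$ indexed by $T_\infty$, and the non-abelian free group $\Sigma_\infty$ acts freely. This gives the general type action and the free subgroup.

For quasimorphisms we use a variant of the counting functions of Brooks \cite{Brooks}. Let $k\geq3$. For $g$ in the free product, let $c_k(g)$ count the subwords $z_0z_1\cdots z_{k+1}$ of its reduced word in which $z_0=z_k$ and no other two letters coincide. Under reduced concatenation, $c_k$ is additive up to an error of $k+1$. So $f_k(g)=c_k(g)-c_k(g^{-1})$ is a quasimorphism. It is invariant under $H_\infty$, so it extends to $Q$ by $f_k(gh)=f_k(g)$ for $g\in\Sigma_\infty$ and $h\in H_\infty$. For distinct letters $z_i$ and $w_i$, put
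\[g_k=z_1\,z_0z_1z_2\cdots z_{k-1}z_0\,w_1\cdots w_k\in\Sigma_\infty.\]
In powers of $g_k$, equal letters occur only at distances $2$, $k$, and more than $k$. Inspecting the pairs at distance $k$ gives $f_k(g_k^m)=m$, while $f_j(g_k^m)=0$ for $3\leq j<k$.

Summing $f_k$ over the coordinates gives a quasimorphism on $Q\wr\Sym(I)$. The elements $(g_k,1,\dots,1)$ lie in the commutator subgroup, by the proof of Lemma \ref{top}. So the homogenisations of these quasimorphisms pull back to a linearly independent family on $G$.
\end{proof}

\section{Concluding remarks}
\label{s:remarks}

On the central extension:

\begin{remark}
The alternating groups $\Gamma$ are not themselves finitely presented. Each $D_m$ is a direct factor of $\Gamma$ and retracts onto a finite alternating group, whose Schur multiplier is non-trivial. So $H_2(\Gamma)$ is infinitely generated. Here the situation differs from that of \cite{OAI}: we must keep an infinitely generated centre, and Proposition \ref{completion} shows that finite quotients detect it.
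\end{remark}

On the results of \cite{FF}:

\begin{remark}
Our group $N$ has no non-abelian free subgroups, no unbounded quasimorphisms and no subgroup of index two. As explained in \cite{FF}, it therefore has no action on a hyperbolic space with a loxodromic element. Some other features of the finitely generated pair in \cite{FF} are not recovered. Our groups have torsion, and $N$ is not normal in $G$. Also, $N$ virtually surjects onto $\Z$, so it acts without a fixed point on a finite-dimensional CAT(0) cube complex.
\end{remark}

On stronger statements:

\begin{remark}
The quotient $D_*$ prevents $G$ from having property (T). We do not know whether an infinite amenable group and a Kazhdan group, both finitely presented and residually finite, can have isomorphic profinite completions. Nor do we know whether amenability is a profinite invariant among groups of type $F_\infty$.
\end{remark}

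\end{document}
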